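# Rough Lipschitz Surfaces on Planar Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly random integer-valued functions on a planar lattice whose values at adjacent sites differ by at most $M$. We prove that on $\mathbb Z^2$ these surfaces are delocalized for every $M\ge2$: there is no periodic Gibbs measure, no height occupies a positive fraction of a large box under any boundary condition, and the variance of height differences on the torus diverges. We also prove delocalization on every periodic planar graph when $M$ is large.

The proof starts from Sheffield's *cluster swapping*, which shows that a localized surface carries two infinite clusters. At vertices of degree four or more these clusters can cross. A second application of cluster swapping, at a higher level, lets us replace the crossings by independent coin tosses without destroying the infinite clusters. The case $M=1$ on $\mathbb Z^2$ remains open.

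## 1 Introduction

A basic problem about a crystal face is to decide whether it stays near one atomic layer or wanders through arbitrarily many. The usual models describe the face by a random integer-valued function on a two-dimensional lattice. At low temperature, integrality pins the surface. At high temperature, one expects it to fluctuate like a real-valued surface. Fröhlich and Spencer [FS] proved this for the discrete Gaussian and solid-on-solid models.

Perhaps the simplest model has no energy at all. One forbids steps larger than $M$ and gives all remaining surfaces equal weight, so that $M$ plays the role of temperature. This surface is expected to be rough on the square lattice (see the discussions in [P, CPST]). To our knowledge, this has not been proved for any $M$.

### 1.1 Lipschitz functions and Gibbs measures

A *planar lattice* is a connected, locally finite graph $G$, embedded in the plane without crossings, which is invariant under translation by $\mathbb Z^2$ and has finitely many vertex orbits. We write $d$ for graph distance and $\Lambda_n$ for the set of sites in $[-n,n]^2$.

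Fix an integer $M\ge1$. An integer-valued function $h$ on the sites is *Lipschitz* if $|h_x-h_y|\le M$ for all adjacent $x,y$. For a finite set $\Lambda$ and a Lipschitz function $\tau$, let $\gamma_\Lambda^\tau$ be the uniform measure on Lipschitz functions that agree with $\tau$ outside $\Lambda$.

A *Gibbs measure* is a probability measure on Lipschitz functions whose conditional law, given the values outside any finite $\Lambda$, is $\gamma^h_\Lambda$. It is *periodic* if it is invariant under a full-rank sublattice $\mathcal L\subset\mathbb Z^2$. The model is *delocalized* if it has no periodic Gibbs measure.

### 1.2 Main results

**Theorem 1.1.** *On $\mathbb Z^2$, the model is delocalized for every $M\ge2$.*

**Theorem 1.2.** *For every planar lattice $G$ there is an $M_0$ such that the model is delocalized for all $M\ge M_0$. The constant $M_0$ depends only on the maximal degree and the maximal face length.*

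**Corollary 1.3.** *In the setting of either theorem,*
$$\lim_{n\to\infty}\ \sup_{\tau}\ \sup_{j\in\mathbb Z}\ \frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\gamma^\tau_{\Lambda_n}(h_x=j)=0 .$$

**Corollary 1.4.** *Let $M\ge2$, and let $h$ be a uniform Lipschitz function on $(\mathbb Z/n\mathbb Z)^2$ with $h_0=0$. Then $\operatorname{Var}(h_x)\to\infty$ as $d(0,x)\to\infty$, uniformly in $n$.*

### 1.3 Overview of remaining sections

In Section 2 we suppose that a periodic Gibbs measure exists and center it at zero. Cluster swapping then produces an infinite path on which $h\ge0$ and every zero is flanked by two sites of height $M$. By symmetry there is such a path for $-h$ too. If the two paths could not cross, planarity would give a contradiction. On $\mathbb Z^2$, however, they can cross at the pattern
$$\begin{matrix}0&M&0\\-M&0&-M\\0&M&0\end{matrix}$$

We would like to award each crossing to one sign by a fair coin. The positive path then loses half of its crossings. In return, it gains passages between positive sites of height less than $M$. Section 3 gives a criterion for the gain to outweigh the loss.

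To verify the criterion we must lower a site of height $M$, which may be held up by a steep hill of any size. We remove the hill by reflecting a cluster at a high level. The reflection can change signs inside the hill, but the rim stays positive, so no connection is affected. Sections 4 and 5 carry this out, and Section 6 proves the corollaries.

### 1.4 Differences from previous work

Cluster swapping and the planar non-coexistence theorem are due to Sheffield [S]. Swapping a surface with its mirror image gives the reflection of Evertz et al. [EHMPS]. Cohen-Alloro and Peled [CP] used this reflection to show that extremal gradients of real Lipschitz functions are rare.

Delocalization of graph homomorphisms from $\mathbb Z^2$ to $\mathbb Z$ was proved in [CPST] and quantified in [DHLRR]. The closest work to ours is that of Lammers [L], who proved delocalization for a class of potentials including ours on planar lattices of degree at most three. Section 2 follows his strategy. His degree restriction rules out the crossings shown above.

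Glazman and Manolescu [GM] treated $M=1$ on the triangular lattice, where a Gaussian free field limit has recently been announced [O]. The methods of [AHPS, LO, DEG] allow higher degrees, but they concern Gaussian, solid-on-solid or annealed Gaussian potentials and do not cover a hard constraint. Real-valued Lipschitz functions on $\mathbb Z^2$ were shown to delocalize in [MP].

The new step here is the removal of crossings in Sections 3–5. It owes its form to Hammersley's comparison of site and bond percolation [H] and to the pivotal-site method of Aizenman and Grimmett [AG].

## 2 Cluster swapping and periodic Gibbs measures

### 2.1 Reflecting clusters

We will often compare probabilities by modifying finitely many heights.

**Lemma 2.1.** *Let $\mu$ be a Gibbs measure. Let $T$ be a measurable map from an event $A$ into an event $B$, such that $Th$ and $h$ always differ at finitely many sites. If $T$ is at most $m$-to-one, then $\mu(A)\le m\,\mu(B)$. In any case, $\mu(A)>0$ implies $\mu(B)>0$.*

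**Proof.** Restrict $T$ to those $h$ that it changes only within $\Lambda_n$. This restriction always has bounded multiplicity. Condition on the heights outside $\Lambda_n$, count configurations, and let $n\to\infty$. ∎

Fix a level $a\in\frac12\mathbb Z$. Call an edge $xy$ *open* if
$$|h_x-a|+|h_y-a|>M,$$
and call the connected components for open edges *$a$-clusters*. An open edge has both endpoints strictly on the same side of $a$, so we may speak of clusters *above* $a$. These are the swapping clusters of the pair $(h,2a-h)$ in the sense of [S, Chapter 8].

For an $a$-cluster $K$, let $h^K$ equal $2a-h$ on $K$ and $h$ elsewhere. Every edge leaving $K$ is closed, so $h^K$ is Lipschitz by the triangle inequality. It has the same $a$-clusters as $h$. Reflecting the cluster of a given site $x$ is therefore an involution, and Lemma 2.1 gives
$$\mu(h_x>a,\ \text{the $a$-cluster of $x$ is finite})\le\mu(h_x<a). \tag{1}$$

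### 2.2 Three cited results

We use the following facts.

**(A)** [S, Theorems 6.3.1 and 9.1.1, Lemma 9.2.1] Consider integer heights on $\mathbb Z^2$ with an $\mathcal L$-periodic, convex, nearest-neighbor gradient potential that allows only bounded steps. For each slope in the interior of the set of allowed slopes, there is exactly one $\mathcal L$-ergodic gradient Gibbs measure, and it is extremal. Extremal Gibbs measures satisfy the FKG inequality.

**(B)** [S, Theorem 9.3.1, Corollary 9.4.6] Suppose the law of a random set $\Gamma\subset\mathbb Z^2$ is periodic and satisfies the FKG inequality. Then it cannot be that $\Gamma$ and $\Gamma^c$ almost surely each have exactly one infinite component.

**(C)** [BK, BLPS] If the law of $\Gamma\subset\mathbb Z^2$ is periodic, then almost surely no component of $\Gamma$ can be split into three or more infinite pieces by deleting finitely many sites.

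To apply these to $G$, approximate its drawing on a fine square grid. This gives a periodic partition of the grid into finite connected *cells*, one for each site of $G$, in which adjacent sites have adjacent cells. Require the height to be constant on each cell, and to change by at most $M\,d(x,y)$ across a grid edge between the cells of $x$ and $y$. The result is our model, written in the form required by (A). The slope zero is interior, since $\lfloor u\cdot x\rfloor$ is Lipschitz for all small $u$.

### 2.3 Consequences of localization

Until the end of Section 5, we assume that a periodic Gibbs measure exists. By passing to an ergodic component, we obtain an $\mathcal L$-ergodic Gibbs measure $\mu$.

**Lemma 2.2.** *Almost surely $h_x=o(|x|)$, and $\mu(h_x=j)>0$ for all $x$ and $j$. The measure $\mu$ satisfies the FKG inequality. After adding a constant to the heights, it is invariant under $h\mapsto c-h$ for some $c\in\{0,1\}$.*

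**Proof.** By the ergodic theorem, the empirical distribution of heights in $\Lambda_n$ converges almost surely to a probability measure $\pi$ on $\mathbb Z$. Given $\varepsilon>0$, choose $k$ with $\pi([-k,k])>1-\varepsilon^2$. Every sufficiently distant $x$ is then within distance $O(\varepsilon|x|)$ of a site where $|h|\le k$. Hence $h_x=o(|x|)$.

It follows that truncating $h$ between $j-d(x,\cdot)$ and $j+d(x,\cdot)$ changes finitely many heights. By Lemma 2.1, $\mu(h_x=j)>0$.

The law of $\nabla h$ is an ergodic gradient Gibbs measure of slope zero, so it is extremal by (A). Moreover, $h$ is almost surely a function of $\nabla h$: it is the only primitive whose empirical distribution is $\pi$. Thus $\mu$ is extremal and satisfies FKG.

By the uniqueness in (A), $-h$ has the same gradient law as $h$. Its law is therefore a vertical translate of $\mu$. Adding an integer to the heights changes $c$ by twice that integer, so we may take $c\in\{0,1\}$. ∎

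Let $\eta=(\eta_x)$ be independent fair $\pm1$ coins, independent of $h$.

**Lemma 2.3.** *Let $\Gamma$ be a subset of a square grid given by an increasing, finite-range, $\mathcal L$-equivariant function of $(h,\eta)$. Suppose that $\Gamma$ contains a point whenever $h\ge1$ at all sites within a fixed distance of it, and omits the point whenever $h\le-1$ at all those sites. Then almost surely $\Gamma$ and $\Gamma^c$ do not both have infinite components.*

**Proof.** The number $N$ of infinite components of $\Gamma$ is almost surely constant. Suppose $N\ge2$, and choose a box that meets $\min(N,3)$ of them with positive probability.

For large $n$, replacing $h$ by $\max\{h,\,1-d(\cdot,\Lambda_n)\}$ puts this box inside $\Gamma$. The replacement changes finitely many heights and only adds points to $\Gamma$. By Lemma 2.1, this contradicts the constancy of $N$ if $N=2$, and contradicts (C) if $N\ge3$.

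Thus $N\le1$, and the same argument applies to $\Gamma^c$. Since $\Gamma$ inherits the FKG inequality, (B) finishes the proof. ∎

Call a self-avoiding path *steep* if $h\ge0$ along it and every neighbor on the path of a zero has height $M$.

**Lemma 2.4.** *The measure $\mu$ is invariant under $h\mapsto-h$. Almost surely:*

1. *every cluster above a level $a\ge0$ is finite;*
2. *there is an infinite steep path;*
3. *the set $\{h\le0\}$ has an infinite component.*

**Proof.** The set $\{h\ge1\}$ has the same law as $\{h\le c-1\}$, which lies in its complement. Applying Lemma 2.3 to the union of its cells shows that $\{h\ge1\}$ has no infinite component. This proves the first item.

Now (1) with $a=0$ gives
$$\mu(h_x\ge1)\le\mu(h_x\le-1)=\mu(h_x\ge c+1).$$
Since $\mu(h_x=1)>0$, we must have $c=0$.

If all clusters above $-\frac12$ were finite, (1) would give $\mu(h_x\ge0)\le\mu(h_x\ge1)$, which is false. So an infinite such cluster exists with positive probability, and hence almost surely. Its open edges satisfy $h_x,h_y\ge0$ and $h_x+h_y\ge M$, so its open paths are steep.

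In particular $\{h\ge0\}$ has an infinite component, and the third item follows by symmetry. ∎

## 3 Replacing steep edges by coin tosses

Attach a *switch* $\xi(t,v)\in\{\text{on},\text{off}\}$ to each ordered pair of adjacent sites, and say that it *belongs to* $t$. In the *natural setting*, the switches belonging to $t$ are on exactly when $h_t=M$.

A *network* is a collection of links between positive sites at distance at most two, determined by the signs of $h$ alone. There are two kinds of link.

- A *plain* link is always usable.
- A *gated* link joins $t$ and $t'$ through a common neighbor $v$ with $h_v=0$. It is usable when $\xi(t,v)$ and $\xi(t',v)$ are both on.

We require that, in the natural setting, the positive sites of any steep path are connected by usable links.

By Lemma 2.4, we can fix a finite connected set $\Lambda$ which, with probability at least $1/2$, both meets an infinite component of $\{h\le0\}$ and contains a positive site of an infinite steep path. Let $\Lambda'\supset\Lambda$ be finite with connected complement. Let $E$ be the event that both of the following hold:

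- **(E1)** $\Lambda$ meets an infinite component of $\{h\le0\}$.
- **(E2)** A path of usable links joins $\Lambda$ to the complement of $\Lambda'$.

The event $E$ is increasing in the switches and depends on finitely many of them. In the natural setting, its probability is at least $1/2$.

Fix $r\in(0,1)$. For a set $A$ of sites, let $\mathbb P_A$ be the following law. The heights have law $\mu$. The switches belonging to sites of $A$ are on with probability $r$, independently of each other and of $h$. All other switches have their natural setting.

For $t\notin A$, let $P$ be the event that $t$ is *pivotal*: $E$ holds if all switches belonging to $t$ are turned on, and fails if they are all turned off. Let $P_1\subset P$ be the event that, in addition, exactly one of these switches is involved in a gated link. Put $P_2=P\setminus P_1$.

**Lemma 3.1.** *Suppose that for all $\Lambda'$, $A$ and $t\notin A$,*
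$$\mathbb P_A(P,\ h_t=M)\le r\,\mathbb P_A(P_1)+r^2\,\mathbb P_A(P_2). \tag{2}$$
*If all switches are on independently with probability $r$, then with positive probability the usable links have an infinite component.*

**Proof.** We compare $\mathbb P_A(E)$ with $\mathbb P_{A\cup\{t\}}(E)$. Outside $P$, the switches belonging to $t$ do not affect $E$. On $P$, their natural setting produces $E$ exactly when $h_t=M$.

On $P$, choose a self-avoiding path that realizes (E2) when these switches are all on. It needs at most two of them, and only one on $P_1$. Fresh random switches at $t$ therefore produce $E$ with probability at least $r$ on $P_1$ and at least $r^2$ on $P_2$.

By (2), adding $t$ to $A$ does not decrease the probability of $E$. After finitely many steps, all relevant switches are random, and $E$ still has probability at least $1/2$. Now let $\Lambda'$ exhaust $G$. ∎

## 4 The square lattice

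Throughout this section, $G=\mathbb Z^2$, $M\ge2$ and $r=1/\sqrt2$.

### 4.1 The network

Write $\sigma=\operatorname{sign}h\in\{-1,0,1\}$. Let $D(v)$ be the sum of $\sigma$ over the four diagonal neighbors $v+(\pm1,\pm1)$.

Call $v$ a *gate* if $h$ vanishes at $v$ and at its four diagonal neighbors, two opposite neighbors of $v$ are positive, and the other two are not. The two positive neighbors are the *ends* of the gate, and we join them by a gated link through $v$.

Two positive sites are joined by a plain link if they are:

- **(a)** adjacent;
- **(b)** opposite corners of a unit square whose other corners are not both negative; or
- **(c)** opposite neighbors of a site $v$ with $h_v=0$ and $D(v)>0$.

We check the requirement of Section 3. Let $x,v,y$ be consecutive sites of a steep path, with heights $M,0,M$. If the path turns at $v$, then (b) applies. Otherwise, each diagonal neighbor of $v$ is adjacent to $x$ or $y$ and so is nonnegative. If one of them is positive, (c) applies. If a third neighbor of $v$ is positive, two links of type (b) connect $x$ to $y$. In the remaining case, $v$ is a gate with both switches on.

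### 4.2 High reflections preserve connections

For a finite connected set $K$, let $\widehat K$ be the union of $K$ and the finite components of its complement.

**Lemma 4.1.** *Let $K$ be a finite cluster of $h$ above the level $a=2M-\frac12$. If $\xi$ and $\xi'$ agree on all switches belonging to sites outside $\widehat K$, then $E$ holds for $(h,\xi)$ if and only if it holds for $(h^K,\xi')$. Moreover, $h$ and $h^K$ have the same gates with an end outside $\widehat K$.*

**Proof.** Let $W$ be the set of sites outside $\widehat K$ that are adjacent to it. An edge from $u\in\widehat K$ to $w\in W$ has $u\in K$ and is closed. Hence both $|h_u-a|$ and $|h_w-a|$ are at most $M-\frac12$. So $u$ and $w$ have height at least $M$ in both $h$ and $h^K$.

In particular, every site that is outside $\widehat K$, or has a neighbor outside $\widehat K$, has the same sign in both configurations. If such a site is a zero, it lies outside $\widehat K\cup W$, so all its neighbors lie outside $\widehat K$. This proves the statement about gates. It also shows that the usable links with both ends outside $\widehat K$ are the same in both configurations.

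An infinite path in $\{h\le0\}$ avoids $W$, and hence avoids $\widehat K$. The same holds for $h^K$. So (E1) holds for both configurations or for neither. Assume it holds. It remains to show that, in either configuration, a path realizing (E2) can be chosen to avoid $\widehat K$. We use three observations.

First, $W$ is connected by plain links with ends in $W$. Indeed, the outer boundary of a finite connected subset of $\mathbb Z^2$ is connected by nearest-neighbor and diagonal steps [T]. If two sites of $W$ are diagonal neighbors, their heights are at least $M$, so the other two corners are nonnegative and (b) applies.

Second, suppose a link joins $x\notin\widehat K\cup W$ to a site of $\widehat K$. A common neighbor of its two ends lies in $W$, so $x$ is linked to $W$ by (a).

Third, each of $\Lambda$ and $(\Lambda')^c$ is connected and contains a site outside $\widehat K$. For $\Lambda$, this uses (E1). If either set meets $\widehat K$, it therefore meets $W$.

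We can thus replace the part of the path between its first and last visits to $\widehat K$ by a path in $W$. ∎

### 4.3 Lowering a pivotal site

**Lemma 4.2.** *Inequality (2) holds.*

**Proof.** We fix the random switches throughout. Changing $h_t$ from one positive value to another changes no sign and no switch belonging to another site. It therefore preserves $P_1$ and $P_2$.

If $t$ is an end of a gate $v$, then all neighbors of $t$ vanish, except possibly the one opposite $v$. On $P_2$, the site $t$ is an end of at least two gates, so all four of its neighbors vanish. Given the other heights and the event $P_2$, the height $h_t$ is then uniform on $\{1,\dots,M\}$. Hence
$$\mathbb P_A(P_2,\ h_t=M)=\tfrac1M\,\mathbb P_A(P_2)\le r^2\,\mathbb P_A(P_2).$$

On $P_1\cap\{h_t=M\}$, let $v$ be the gate with end $t$, and let $z$ be the neighbor of $t$ opposite $v$. Then $0\le h_z\le2M$. There are two cases.

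*Case 1: $h_z<2M$.* We lower $h_t$ to $M-1$. The result is Lipschitz and lies in $P_1$, since $M-1\ge1$.

*Case 2: $h_z=2M$.* Let $K$ be the cluster of $z$ at level $2M-\frac12$, which is finite by Lemma 2.4. By Lemma 4.1, switches belonging to $\widehat K$ do not affect $E$, so $t\notin\widehat K$. The same lemma shows that $h^K\in P_1$, with the same gate $v$. Since $h^K_z=2M-1$, we may now lower the height at $t$ to $M-1$, as in Case 1.

In each case the map is injective, because $v$, and hence $z$, can be read from the image. Lemma 2.1 gives
$$\mathbb P_A(P_1,\ h_t=M)\le2\,\mathbb P_A(P_1,\ h_t=M-1).$$
The left side is therefore at most $\frac23\mathbb P_A(P_1)$. Since $\frac23<r$, the lemma follows. ∎

### 4.4 Completing the proof of Theorem 1.1

Let all switches be independent. By Lemmas 3.1 and 4.2, the usable links have an infinite component with positive probability.

At each gate $v$, set $\eta_v=1$ if both of its switches are on, and $\eta_v=-1$ otherwise. Toss fresh fair coins at all other sites. Distinct gates use distinct switches, and $r^2=\frac12$. So $\eta$ is a family of independent fair coins, independent of $h$.

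Define $\Gamma\subset\frac12\mathbb Z^2$ as follows.

- A site $v\in\mathbb Z^2$ belongs to $\Gamma$ if $h_v>0$, or if $h_v=0$ and $2D(v)+\eta_v>0$.
- The center of an edge or unit square belongs to $\Gamma$ if the sum of $\sigma$ over its two or four corners is positive.

The ends of every usable link are connected in $\Gamma$. For types (a) and (c), and for gated links, follow the straight segment. For a link of type (b) from $x$ to $y$ with nonnegative corner $w$, pass through the midpoint of $xw$, the center of the square, and the midpoint of $wy$.

Thus $\Gamma$ has an infinite component with positive probability, and hence almost surely. The set $\Gamma(-h,-\eta)$ has the same law and is disjoint from $\Gamma(h,\eta)$. So $\Gamma^c$ also has an infinite component almost surely. But $\Gamma$ is increasing in $(h,\eta)$ and satisfies the other hypotheses of Lemma 2.3, a contradiction. ∎

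## 5 General planar lattices

Let $\Delta$ be the maximal degree of $G$, and let $\ell$ be the maximal length of a face boundary. Set
$$r=\frac1{2\Delta},\qquad R=\ell+2,\qquad a=RM,$$
and let $b=\Delta^{R+1}$, which bounds the size of any ball of radius $R$. We prove Theorem 1.2 with $M_0=8\Delta^24^b$.

Join adjacent positive sites by plain links. Join any two positive neighbors of a zero $v$ by a gated link through $v$. This is a network in the sense of Section 3.

**Lemma 5.1.** *Reflecting a finite cluster $K$ above the level $a$ preserves the event $P$.*

**Proof.** Both $\widehat K$ and its complement are connected, so the edges between them form a cycle in the planar dual. Let $W$ be the set of sites on the faces visited by this cycle. Then $W$ is connected and contains both endpoints of every edge leaving $\widehat K$.

Those edges are closed, so their endpoints have heights within $M$ of $a$. Every site of $W$ therefore has height at least $a-M-\ell M>0$, in both $h$ and $h^K$.

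It follows that neither a path of nonpositive sites nor a gated link can use an edge leaving $\widehat K$. So (E1) is unaffected by the reflection, as are the links between sites outside $\widehat K$. Under (E1), if $\Lambda$ or $(\Lambda')^c$ meets $\widehat K$, then it meets $W$.

Any path realizing (E2) can thus be rerouted to use only links outside $\widehat K$ and plain links within $W$. Hence $E$ is unaffected both by the reflection and by the switches belonging to $\widehat K$. ∎

**Lemma 5.2.** *For every integer $j$ with $\frac{M+1}2\le j\le M$,*
$$\mathbb P_A(P,\ h_t=M)\le4^b\,\mathbb P_A(P,\ h_t=j).$$

**Proof.** Fix the random switches, and let $B$ be the ball of radius $R$ about $t$. First reflect all clusters above $a$ that meet $B$. They are finite by Lemma 2.4. This map is at most $2^b$-to-one, and it preserves $P\cap\{h_t=M\}$. We may therefore assume $h\le a$ on $B$, at the cost of a factor $2^b$.

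Let $S$ consist of:

- the sites at distance at least $R$ from $t$;
- the sites where $h\le0$;
- the sites other than $t$ that have height $M$ and a zero neighbor.

Put $f=h$ on $S$ and $f=1$ elsewhere, and define
$$g_u=\max_w\,\{f_w-M\,d(u,w)\}.$$
Then $g$ is Lipschitz and $f\le g\le h$.

We claim that $g_t=1$. A site $w\in S$ with $d(t,w)<R$ has $f_w\le M$, so it contributes at most $0$. If $d(t,w)\ge R$, a geodesic from $t$ to $w$ passes through a site at distance $R$ from $t$. So $w$ contributes at most $a-RM=0$. This proves the claim.

Let $\lambda=(j-1)/(M-1)\in[\frac12,1]$, and set
$$h'=\lceil\lambda h+(1-\lambda)g\rceil .$$
This function is Lipschitz, agrees with $h$ on $S$, has the same signs as $h$, and satisfies $h'\le h$ and $h'_t=j$.

A site $u\ne t$ with a zero neighbor has $h'_u=M$ exactly when $h_u=M$. So no relevant switch belonging to another site has changed, and $h'\in P$.

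For the same reason, $h'$ determines $S$, and hence $g$. Since $\lambda\ge\frac12$, there are then at most two possible values of each $h_u$ with $u\notin S$. The map $h\mapsto h'$ is thus at most $2^b$-to-one, and Lemma 2.1 applies. ∎

**Proof of Theorem 1.2.** Lemma 5.2 applies to at least $M/2$ values of $j$. Summing over them gives, for $M\ge M_0$,
$$\mathbb P_A(P,\ h_t=M)\le\frac{2\cdot4^b}{M}\,\mathbb P_A(P)\le r^2\,\mathbb P_A(P).$$
So Lemma 3.1 applies.

With independent switches, the event that some $\xi(\cdot,v)$ is on has probability at most $\Delta r=\frac12$. These events are independent for different $v$. We can therefore choose the fair coins $\eta$ so that $\eta_v=1$ whenever this event occurs.

Every usable link then lies in $\{2h+\eta>0\}$, so this set almost surely has an infinite component. Its complement has the same law. Applying Lemma 2.3 to the union of its cells gives a contradiction. ∎

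## 6 Level sets and tori

**Proof of Corollary 1.3.** Suppose the assertion fails along a sequence of boxes. By shifting the boundary conditions, we may take $j=0$. Translate each measure by a uniformly chosen integer vector in the box, and take a subsequential limit with heights in the compact space $\mathbb Z\cup\{\pm\infty\}$.

The limit is periodic, and with positive probability some height is zero. By the Lipschitz condition, all heights are finite as soon as one is. The Gibbs property passes to the limit, since it consists of equalities between probabilities of cylinder events with finite values. Conditioning on finite heights gives a periodic Gibbs measure, a contradiction. ∎

For the torus we need a monotonicity property of the type found by Messager and Miracle-Solé [MM]. It follows from one more cluster swap. Write $v(x)=\mathbb E(h_x-h_0)^2$, with coordinates chosen in $[-n/2,n/2]$.

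**Lemma 6.1.** *The function $v$ is nondecreasing in $|x_1|$ and in $|x_2|$.*

**Proof.** Let $0\le i\le n/2-1$. Let $\rho$ be the reflection $x_1\mapsto2i+1-x_1$, and let $H$ be the half-torus containing $0$ that lies strictly between its two fixed lines. Normalize $h$ by $\min h=0$, and condition on all the unordered pairs $\{h_u,h_{\rho u}\}$.

What remains to be chosen is the sign of each nonzero difference $h_u-h_{\rho u}$, for $u\in H$. Maxima and minima of Lipschitz functions are Lipschitz. Hence each edge within $H$ either imposes no constraint or forces two signs to agree. Edges meeting a fixed line impose no constraint.

The signs are therefore independent fair coins on clusters. For $w=(i,x_2)$, we obtain
$$0\le\mathbb E\big[(h_0-h_{\rho0})(h_w-h_{\rho w})\big]=v(\rho w)-v(w).$$
Since $\rho w=(i+1,x_2)$, the lemma follows from the symmetries of the torus. ∎

**Proof of Corollary 1.4.** Suppose that $v(x)\le C$ and $\|x\|_\infty\ge k$. For $\|y\|_\infty\le k$, Lemma 6.1 gives
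$$v(y)\le2v(y_1,0)+2v(0,y_2)\le4C.$$
By Chebyshev's inequality, each site of the box $\{1,\dots,k-1\}^2$ has $|h|\le\sqrt{8C}$ with probability at least $1/2$. Condition on the heights outside this box. Corollary 1.3 then bounds $k$ in terms of $C$ and $M$. ∎

## 7 Open problems

**The case $M=1$.** Our proof does not cover $M=1$ on $\mathbb Z^2$. Sections 2 and 3 still apply, but lowering a site of height one changes its sign, so Lemma 4.2 fails.

**Rates and individual sites.** One expects the variance in Corollary 1.4 to grow logarithmically, but our argument gives no rate. For a box with zero boundary values, Corollary 1.3 gives divergence of the variance at all but a vanishing fraction of the sites. It does not single out the center.

**Unbounded steps.** Does every symmetric convex potential delocalize on every planar lattice at high temperature? The bound on the steps is what keeps the rim positive in Lemmas 4.1 and 5.1.
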